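\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\wt}{\widetilde}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Large blow-ups and the geography of symplectic 6-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed symplectic $6$-manifold has seven characteristic numbers: $\omega^3$, $c_1\omega^2$, $c_1^2\omega$, $c_2\omega$, $c_1^3$, $c_1c_2$ and $c_3$.
We determine the values they can take. The only restrictions are $\omega^3>0$ and the classical congruences for the Chern numbers, whatever the fundamental group.
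In fact, all the numbers other than $c_1c_2$ can be prescribed by blowing up any given manifold and deforming the form.
In particular, every closed symplectic manifold of dimension $2n\geq6$ has an iterated blow-up with $c_1\omega^{n-1}>0$.
This gives a negative answer, in every dimension at least six, to the question of Boucksom, Demailly, P\u{a}un and Peternell whether such a manifold must be covered by pseudoholomorphic spheres.
The main ingredient is a blow-up whose exceptional divisor has negative volume.
\end{abstract}

\maketitle

\section{Introduction}

Lefschetz pencils produce many symplectic $4$-manifolds, but Seiberg--Witten theory restricts the characteristic numbers of the results.
For example, a closed symplectic $4$-manifold with $c_1\cdot[\omega]>0$ is rational or ruled, by a theorem of Liu \cite{Liu} and Ohta--Ono \cite{OO}.
Hayano \cite{Hay} has developed the corresponding machinery in dimension six.
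He constructs symplectic $6$-manifolds from compatible pairs of monodromies, computes $c_3$ and $c_1c_2$ from these pairs, and asks for $c_1^3$ and the triple cup product.
Behind such computations lies the question of which values can occur at all.

For the three Chern numbers this was settled by Halic \cite{Hal}, and for arbitrary fundamental groups by Torres and Yazinski \cite{TY}.
These results leave out the numbers involving $[\omega]$, which are the ones appearing in the main inequalities of projective geometry.
For instance, a projective manifold with $c_1\omega^{n-1}>0$ for a K\"ahler form $\omega$ is uniruled.
Boucksom, Demailly, P\u{a}un and Peternell \cite{BDPP} asked for a symplectic version: if a closed symplectic manifold has $c_1\omega^{n-1}>0$ and $J$ is a compatible almost complex structure, is it covered by $J$-holomorphic spheres?
Wu \cite{Wu} recently found aspherical counterexamples in dimensions $2n\geq 10$, and points out that his construction does not resolve dimensions $6$ and $8$.

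This paper has the following two purposes.
\begin{enumerate}[(I)]
\item To determine all the values of the seven characteristic numbers of closed symplectic $6$-manifolds.
\item To decide the question of \cite{BDPP} in the remaining dimensions.
\end{enumerate}

As for (I), let $X$ be any closed symplectic $6$-manifold.
We show that blow-ups and deformations inside an arbitrary open subset of $X$ can give $c_1\omega^2$, $c_1^2\omega$ and $c_2\omega$ any real values, and $c_1^3$ and $c_3$ any even values, with the volume prescribed as well (Theorem~\ref{thm:main}).
Consequently no inequality other than $\omega^3>0$ holds among the seven numbers (Corollary~\ref{cor:geography}).
In particular, the conjectured existence of symplectic forms on almost complex $6$-manifolds with a class of non-zero cube \cite[Conjecture 6.1]{Eli} cannot be refuted by such an inequality.

As for (II), every closed symplectic manifold of dimension $2n\geq6$ has an iterated blow-up with $c_1\omega^{n-1}>0$ (Theorem~\ref{thm:alldim}).
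The answer to the question is negative in all these dimensions, and in dimension six there are non-uniruled examples with any finitely presented fundamental group (Corollary~\ref{cor:BDPP}).
By the theorem of Liu and Ohta--Ono, six is the lowest dimension with non-uniruled examples.

The mechanism is the following.
Suppose that we blow up a surface $C$ lying in a symplectic hypersurface $(Q,\sigma)$ with trivial normal bundle.
The size $s$ of the blow-up can be increased as long as the classes $[\sigma]-s\PD[C]$ are represented by a path of symplectic forms on $Q$.
When $C\cdot C>0$, the Hodge index theorem stops this process early in the K\"ahler category.
Symplectically it can go on until the exceptional divisor has negative volume, and the divisor then contributes positively to $c_1\omega^2$.
We localize this effect near an isotropic surface of genus two and amplify it by coverings and rescaling.

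The use of paths of symplectic forms that violate the Hodge index theorem goes back to McDuff's circle actions \cite{McD88} and to Karshon's non-log-concave Duistermaat--Heckman measure \cite{Kar}.
Our enlargement of a blow-up is a version of the inflation of Lalonde--McDuff \cite{LM}; see \cite{LRZ} for related deformations in dimension six.
Making a Lagrangian surface symplectic by a small perturbation is due to Gompf \cite{Gom}, and the adjustment of Chern numbers by blow-ups follows Halic \cite{Hal}.

Our manifolds are blow-ups, and their symplectic classes are real rather than integral.
The results therefore do not settle the existence problem on a given smooth manifold, nor the geography of minimal or monotone manifolds (see Problem~\ref{prob}).

The paper is organized as follows.
Section~\ref{sec:statements} introduces the operations we use and states the results.
Section~\ref{sec:large} gives a criterion for enlarging a blow-up.
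Section~\ref{sec:local} constructs the local models in $\C^3$, and Section~\ref{sec:proofs} contains the proofs of the main results.
Section~\ref{sec:example} describes an explicit example on a projective threefold.

\subsection*{Conventions and notations}
Manifolds are connected and have no boundary, but need not be compact.
On $\C$ we put $\rho=\pi|z|^2$ and $\vartheta=d\arg z/2\pi$, so that the standard form is $\omega_\C=d\rho\wedge\vartheta$, and we write $D(R)=\{\rho<R\}$.
Connection forms on circle bundles have integral $1$ over a fiber.
On a closed manifold, a product of classes of top degree also denotes its value on the fundamental class.
A closed symplectic manifold is \emph{uniruled} if some genus zero Gromov--Witten invariant in a non-zero class, with a point among its insertions, is non-zero.

\section{Blow-ups and characteristic numbers}\label{sec:statements}

\subsection{Modifications}
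Let $C$ be a closed symplectic submanifold of $(W,\omega)$.
Identify a neighborhood of $C$ with a neighborhood of the zero section in its normal bundle, and choose a tame almost complex structure given there by a unitary connection.
It lifts to the blow-up $\varpi:\wt W\to W$.
Let $E$ be the exceptional divisor, and let $\kappa$ be a compactly supported closed $2$-form which represents $-\PD[E]$ and is positive on the fibers of $E\to C$.
The form $\varpi^*\omega$ is non-negative on complex lines and vanishes only on those tangent to these fibers.
Hence $\varpi^*\omega+\delta\kappa$ is symplectic for small $\delta>0$.
We call this a \emph{small blow-up}; up to deformation it is the usual symplectic blow-up \cite{McD84}.

\begin{definition}
A \emph{modification} of $(W,\omega)$ is a symplectic manifold obtained from it by finitely many small blow-ups and compactly supported deformations of the symplectic form.
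It is \emph{supported} in an open set $U\subset W$ if all these operations take place over a compact subset of $U$.
\end{definition}

A modification supported in $U$ agrees with $(W,\omega)$ outside $U$, and it has the same fundamental group as $W$.

\subsection{Statements of the results}

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a closed symplectic $6$-manifold and $U\subset X$ a non-empty open set.
Let $v,x,y,z\in\R$ and $a,b\in2\Z$, where
\[
\int_{X\setminus U}\omega^3<v<\int_X\omega^3 .
\]
There is a modification $(\wt X,\wt\omega)$ of $(X,\omega)$, supported in $U$, such that
\[
\wt\omega^3=v,\quad c_1\wt\omega^2=x,\quad c_1^2\wt\omega=y,\quad c_2\wt\omega=z,\quad c_1^3=a,\quad c_3=b .
\]
\end{theorem}

The seventh number $c_1c_2$ is unchanged by modifications.

\begin{corollary}\label{cor:geography}
Let $G$ be a finitely presented group.
A tuple in $\R^4\times\Z^3$ is equal to
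\[
(\omega^3,\ c_1\omega^2,\ c_1^2\omega,\ c_2\omega;\ c_1^3,\ c_1c_2,\ c_3)
\]
for some closed symplectic $6$-manifold with fundamental group $G$ if and only if its first entry is positive and its last three entries are divisible by $2$, $24$ and $2$, respectively.
\end{corollary}

\begin{theorem}\label{thm:alldim}
Every closed symplectic manifold of dimension $2n\geq6$ has a modification with $c_1\wt\omega^{n-1}>0$.
\end{theorem}

\begin{corollary}\label{cor:BDPP}
\begin{enumerate}[(1)]
\item For every $n\geq3$ there are a closed symplectic $2n$-manifold with $c_1\omega^{n-1}>0$, a compatible almost complex structure $J$, and a non-empty open set which meets no non-constant $J$-holomorphic sphere.
\item Every finitely presented group is the fundamental group of a closed symplectic $6$-manifold which has $c_1\omega^2>0$ and is not uniruled.
\end{enumerate}
\end{corollary}

\noindent The proofs are given in Section~\ref{sec:proofs}.

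\subsection{Defects}
Let $\wt W$ be a modification of a symplectic $6$-manifold $W$.
Take a compact domain $K\subset W$ whose interior supports the modification, and let $\wt K\subset\wt W$ be its preimage.
Choose unitary connections on the two tangent bundles which agree near the closure of $W\setminus K$.
The \emph{defect}
\[
\mathbf d=(d_3,d_2,d_1,e)\in\R^4
\]
consists of the integrals of the forms $\omega^3$, $c_1\omega^2$, $c_1^2\omega$, $c_2\omega$ over $\wt K$ minus those over $K$.
By Stokes' theorem it does not depend on the choices.
If $W$ is an open subset of a closed manifold, $\mathbf d$ is the change in the corresponding four characteristic numbers of that manifold.

Defects add when modifications are performed in succession, and they are multiplied by the degree under pull-back by a finite covering.
A deformation by compactly supported exact forms has defect zero.
Multiplying the symplectic forms by $\lambda>0$ changes the defect to
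\begin{equation}\label{eq:scale}
(\lambda^3d_3,\ \lambda^2d_2,\ \lambda d_1,\ \lambda e).
\end{equation}

A symplectic form $\wt\omega$ on a blow-up, deformation equivalent to the small one, has \emph{size} $s$ if $\wt\omega-\varpi^*\omega$ represents $-s\PD[E]$ in compactly supported cohomology.

\begin{lemma}\label{lem:formulas}
The blow-up of size $s$ at a point has defect
\begin{equation}\label{eq:point}
(-s^3,\ -2s^2,\ -4s,\ 0)
\end{equation}
and changes $(c_1^3,c_1c_2,c_3)$ by $(-8,0,2)$.
Let $C$ be a symplectic surface of genus $g$ and area $\alpha$, and put $k=c_1\cdot C$.
The blow-up of size $s$ along $C$ has defect
\begin{equation}\label{eq:curve}
\bigl(-3s^2\alpha+s^3(2g-2+k),\ \ -2s\alpha+s^2(2g-2),\ \ -\alpha+s(2g-2-k),\ \ \alpha-sk\bigr)
\end{equation}
and changes $(c_1^3,c_1c_2,c_3)$ by $(2g-2-2k,\ 0,\ 2-2g)$.
\end{lemma}

\begin{proof}
We use the Chern classes of a symplectic blow-up \cite{GP}, and omit $\varpi^*$ and $\PD$.
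For a point, $\wt c_1=c_1-2E$, $\wt c_2=c_2$, $E^3=1$, and $E$ annihilates pulled-back classes of positive degree.
For a surface,
\[
\wt c_1=c_1-E,\qquad \wt c_2=c_2+[C]-c_1E,\qquad E^3=-(2g-2+k).
\]
Moreover $\xi E^2=-\xi\cdot C$ and $\zeta E=0$ for pulled-back classes $\xi$ of degree two and $\zeta$ of degree four.
Substituting $\wt\omega=\omega-sE$ gives the formulas.
The number $c_3$ is the Euler characteristic.
\end{proof}

\section{Large blow-ups}\label{sec:large}

In this section we give a condition under which a blow-up along a surface can have a prescribed size.
The condition involves only a $4$-manifold containing the surface.

\begin{proposition}\label{prop:large}
Let $(Q,\sigma)$ be a symplectic $4$-manifold, $C\subset Q$ a closed symplectic surface, and $\tau$ a compactly supported closed $2$-form representing $\PD[C]\in H^2_c(Q;\R)$.
Let $0<s<R$, and suppose that
\[
\sigma_u=\sigma-u\tau
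\]
is non-degenerate for every $u\in[0,s]$.
Then $N=(Q\times D(R),\sigma+\omega_\C)$ has a modification which is a blow-up of size $s$ along $C\times\{0\}$.
\end{proposition}

\begin{proof}
Put $\Omega=\sigma+\omega_\C$ and fix $0<\epsilon<R-s$.
We form the blow-up $\varpi:\wt N\to N$ using the product of $\C$ with a tubular neighborhood of $C$ in $Q$.
The proper transform $\widehat Q$ of $Q\times\{0\}$ then projects diffeomorphically to $Q$, and we identify the two.

Choose the form $\kappa$ with support in $\{\rho<\epsilon\}$.
Its restriction to $\widehat Q$ represents $-\PD[C]$, so $\kappa|_{\widehat Q}+\tau=d\gamma$ with $\gamma$ compactly supported.
Extend $\gamma$ to a compactly supported $1$-form on $Q\times D(\epsilon)$, and subtract $\varpi^*d\gamma$ from $\kappa$.
This does not affect $\kappa$ on the fibers of $E$, and now $\kappa|_{\widehat Q}=-\tau$.
Fix $\delta\in(0,s)$ so small that $\Omega_\delta=\varpi^*\Omega+\delta\kappa$ is a small blow-up form.
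It restricts to $\sigma_\delta$ on $\widehat Q$.

The normal bundle of $\widehat Q$ is trivialized by $z$ away from $C$, and its Euler class relative to this trivialization is $-\PD[C]$.
So it has a unitary connection form $\theta$ with $d\theta=\tau$, equal to $\vartheta$ outside a compact subset of $Q$.
Let $r$ be $\pi$ times the squared norm on this bundle.
By the symplectic neighborhood theorem, for some $0<r_0<\delta$ a neighborhood of $\widehat Q$ in $\{\rho<\epsilon\}$ is identified with $\{r<r_0\}$ so that
\[
\Omega_\delta=\sigma_\delta+d(r\theta)=\sigma_{\delta-r}+dr\wedge\theta .
\]
Outside a compact subset of $Q$ we take the identification to be the identity, with $r=\rho$.

Let $\chi(r)$ be a non-decreasing function equal to $0$ near $0$ and to $1$ near $r_0$.
The closed form
\[
\Theta=d(\chi\theta)-\tau
\]
vanishes near $r=r_0$. Extended by zero, it is a Thom form of $\widehat Q$.
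For $0\leq w\leq s-\delta$ we have, on $\{r<r_0\}$,
\[
\Omega_\delta+w\Theta=\sigma_{\delta-r+w(1-\chi)}+(1+w\chi')\,dr\wedge\theta .
\]
The subscript lies in $(0,s]$, so this form is symplectic.

Since $R-\epsilon>s$, there is a rotation invariant $2$-form $\psi$, compactly supported in $\{\epsilon<\rho<R\}\subset\C$, such that $\int\psi=1$ and $\omega_\C-s\psi$ is an area form.
On this annulus $\Omega_\delta+w\Theta$ is the product form.
Thus
\[
\Omega'_w=\Omega_\delta+w(\Theta-\psi),\qquad 0\leq w\leq s-\delta,
\]
is a path of symplectic forms.
If $Q$ is closed, this path is compactly supported.
Since $\PD[\widehat Q]=[\psi]-\PD[E]$, the form $\Omega'_w$ has size $\delta+w$, and we are done.

Suppose that $Q$ is not compact.
Outside a compact subset of $Q$ we have $\Omega'_w=\sigma+\nu_w$, where $\nu_w$ is a rotation invariant area form on $D(R)$ of total area $R$, equal to $\omega_\C$ near the center and near the boundary.
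There is a smooth family of radial diffeomorphisms $h_w$ of $D(R)$, equal to the identity near the center and the boundary, with $h_0=\mathrm{id}$ and $h_w^*\nu_w=\omega_\C$.
The maps $\mathrm{id}\times h_w$ lift to $\wt N$, and the pull-backs of the $\Omega'_w$ form a compactly supported deformation of $\Omega_\delta$.

It remains to find the size in this case.
We have $H^2_c(N;\R)=H^0_c(Q;\R)=0$, so $H^2_c(\wt N;\R)$ is spanned by $\PD[E]$.
This class restricts on $\widehat Q$ to $[\tau]$, which is non-zero because $C$ has positive area.
The last form of the deformation restricts on $\widehat Q$ to $\sigma-s\tau$, so its size is $s$.
\end{proof}

\begin{remark}
The exceptional divisor has volume $\wt\omega^2\cdot E=2s\alpha-s^2\,C\cdot C$, where $\alpha$ is the area of $C$.
This is negative when $s\,C\cdot C>2\alpha$.
In that range $E$ is no longer a symplectic submanifold with its usual orientation, although the form is a deformation of the small blow-up form.
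\end{remark}

\section{Local models}\label{sec:local}

A modification of $\C^3$ can be rescaled and inserted into any Darboux ball.
In this section we construct enough of them to move the characteristic numbers in every direction.
We use two consequences of Gromov's $h$-principles \cite{Gro} (see also \cite{EM}, and \cite{Li} for (H2)).
Let $f$ be a map from a closed oriented surface to a symplectic $6$-manifold $(W,\omega)$.
\begin{enumerate}[(H1)]
\item If $\int f^*\omega=0$, then $f$ is homotopic to an isotropic embedding.
\item If $\int f^*\omega>0$, then $f$ is homotopic to a symplectic embedding.
\end{enumerate}
The formal data for these $h$-principles always exist, because the Stiefel manifolds $U(3)/U(1)$ and $U(3)/U(2)$ are $2$-connected. General position turns the immersions into embeddings.
In (H1) the symplectic normal bundle is a complex line bundle of degree $\int f^*c_1$.
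If this degree is zero, the surface $\Lambda$ has a neighborhood symplectomorphic to a neighborhood of $\Lambda\times\{0\}$ in $T^*\Lambda\times\C$.

\subsection{A toric model}
Blow up the origin of $\C^3$ with size $1$, and then a line in the exceptional plane with size $t\in(0,1)$.
In terms of the moment map $(\rho_1,\rho_2,\rho_3)$, this is the symplectic cut along
\[
\rho_1+\rho_2+\rho_3\geq1,\qquad 2\rho_1+\rho_2+\rho_3\geq1+t .
\]
We denote this modification by $P_t$.
The line has $g=0$, $\alpha=1$ and $k=2$, so Lemma~\ref{lem:formulas} gives
\begin{equation}\label{eq:toric}
(d_1,e)(P_t)=(-5-4t,\ 1-2t).
\end{equation}

\begin{lemma}\label{lem:chern}
Every element of $(2\Z)^2$ is the change in $(c_1^3,c_3)$ under some modification of $\C^3$.
\end{lemma}

\begin{proof}
The manifold $P_{1/4}$ is simply connected.
Let $\ell$ be the pull-back of the class of a line in the first exceptional divisor, and let $\ell'$ be the class of a fiber of the second.
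Their areas are $1$ and $1/4$, and their Chern numbers are $2$ and $1$.
For $k\in\Z$ and large $j$, the class $j(\ell-2\ell')+k\ell'$ has positive area and Chern number $k$.
By (H2) it is represented by a symplectic surface of any genus $g\geq0$, and finitely many such surfaces can be made disjoint.
Their small blow-ups change $(c_1^3,c_3)$ by the vectors $(2g-2-2k,2-2g)$.
These vectors generate $(2\Z)^2$ as a semigroup, so they can also compensate for the change made by $P_{1/4}$ itself.
\end{proof}

\subsection{A positive model}
The following is the main step.

\begin{proposition}\label{prop:positive}
There is a modification of $\C^3$ whose defect satisfies
\[
d_2>0,\qquad d_1>16|e| .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: an essential isotropic torus.}
Let $(W,\omega)$ be the blow-up of $\C^3$ at two points, both with size $1$.
Its defect is $(-2,-4,-8,0)$.
Let $\ell_1,\ell_2$ be lines in the exceptional planes $E_1,E_2$.
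The class $\ell_1-\ell_2$ has area zero and Chern number zero, and it is represented by a map from $T^2=\R^2/\Z^2$.
By (H1), for some $r_1,R_1>0$ a neighborhood of an isotropic torus in this class contains the closure of
\[
V=\{|p|<r_1\}\times D(R_1)\subset T^*T^2\times\C,
\]
and $\omega$ is given there by $\Omega_0=\sum dp_i\wedge dq_i+\omega_\C$.
Put $\zeta_0=dq_1\wedge dq_2$. The form $\Omega_0+a\zeta_0$ is symplectic for every $a\in\R$.

The compactly supported class $-\PD[E_1]$ has value $1$ on the torus.
It is therefore represented by a compactly supported closed form $\zeta$ on $W$ with $\zeta|_V=\zeta_0$.
For small $\epsilon>0$, the manifold $(W,\omega+\epsilon\zeta)$ is a modification of $\C^3$.
Its defect is $(-2,-4,-8,0)+O(\epsilon)$, and it contains $(V,\Omega_0+\epsilon\zeta_0)$.

\emph{Step 2: a blow-up whose size is independent of the area of its center.}
Let $\Lambda$ be a closed oriented surface of genus two.
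Apply (H1) in $(V,\Omega_0)$ to a degree one map $\Lambda\to T^2\subset V$.
We obtain a relatively compact open subset
\[
Q\times D(R)\subset V,\qquad \Omega_0=\omega_{\mathrm{can}}+\omega_\C,
\]
where $Q$ is an open disk bundle in $T^*\Lambda$.
Let $\beta$ be an area form on $\Lambda$ of total area $1$, pulled back to $Q\times D(R)$.
Near $\Lambda$ it is cohomologous to $\zeta_0$.
After shrinking $Q$ and $R$, there is thus a compactly supported $1$-form $\gamma$ on $V$ with $\zeta_0+d\gamma=\beta$ on $Q\times D(R)$.

Let $\tau$ be a compactly supported Thom form of $\Lambda\subset Q$.
The form $\omega_{\mathrm{can}}+a\beta$ is symplectic for every $a$.
Hence we can fix $s\in(0,R)$ and $a_0>0$ such that the forms
\[
\omega_{\mathrm{can}}+a\beta-u\tau\quad\text{on }Q,\qquad \Omega_0+a(\zeta_0+t\,d\gamma)\quad\text{on }V
\]
are symplectic whenever $0\leq a\leq a_0$, $0\leq u\leq s$ and $0\leq t\leq1$.
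Note that $s$ does not depend on $a$.

Let $0<a\leq a_0$.
Deform $\Omega_0+a\zeta_0$ to $\Omega_0+a(\zeta_0+d\gamma)$; this has defect zero.
On $Q\times D(R)$ the new form is $(\omega_{\mathrm{can}}+a\beta)+\omega_\C$, and $\Lambda$ is now a symplectic surface of area $a$ with $c_1\cdot\Lambda=0$.
Proposition~\ref{prop:large} provides a blow-up of size $s$ along it.
By \eqref{eq:curve} we have obtained a modification $M_a$ of $(V,\Omega_0+a\zeta_0)$ with defect
\begin{equation}\label{eq:Ma}
\bigl(2s^3-3s^2a,\ \ 2s^2-2sa,\ \ 2s-a,\ \ a\bigr).
\end{equation}

\emph{Step 3: amplification.}
For a positive integer $m$ put $V_m=\{|p|<r_1\}\times D(R_1/m)$.
The map
\[
\Phi_m:V_m\to V,\qquad \Phi_m(q,p,z)=(mq,\ p,\ \sqrt m\,z),
\]
is a covering of degree $m^2$, and
\[
\Phi_m^*(\Omega_0+a\zeta_0)=m(\Omega_0+ma\zeta_0).
\]
Pull back $M_a$ by $\Phi_m$ and divide the form by $m$.
This gives a modification of $(V_m,\Omega_0+ma\zeta_0)$.
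By \eqref{eq:scale} and \eqref{eq:Ma}, its defect has
\[
(d_2,d_1,e)=\bigl(2s^2-2sa,\ \ m(2s-a),\ \ ma\bigr).
\]

The disk $D(R_1)$ contains $j=j(m)$ disjoint translates of $D(R_1/m)$, where $j(m)\to\infty$ as $m\to\infty$.
Put $\epsilon=ma$, and insert the modification into each of the resulting $j$ disjoint copies of $V_m$ in $(W,\omega+\epsilon\zeta)$.
For fixed $m$, this is a modification of $\C^3$ for all small $a>0$, and as $a\to0$ its defect satisfies
\[
(d_2,d_1,e)\longrightarrow\bigl(2js^2-4,\ \ 2jms-8,\ \ 0\bigr).
\]
Choose $m$ so large that the first two limits are positive, and then choose $a$ sufficiently small.
\end{proof}

\subsection{Approximating an arbitrary defect}

\begin{lemma}\label{lem:approx}
Let $B\subset\C^3$ be an open ball, $(x,y,z)\in\R^3$ and $\eta>0$.
There is a modification supported in $B$ whose defect is within distance $\eta$ of $(0,x,y,z)$.
\end{lemma}

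\begin{proof}
A fixed modification of $\C^3$, with its form multiplied by a small $\lambda>0$, is supported in a ball of radius $O(\sqrt\lambda)$.
So any fixed ball has room for $c\lambda^{-3}$ disjoint copies of it, for some $c>0$.
Choose two disjoint balls $B',B''\subset B$.

If $x\neq0$, take a modification whose $d_2$ has the sign of $x$: a point blow-up if $x<0$, and the one in Proposition~\ref{prop:positive} if $x>0$.
Insert $\lfloor x/(\lambda^2d_2)\rfloor$ copies of it, scaled by $\lambda$, into $B'$.
By \eqref{eq:scale} the first two entries of the total defect are $O(\lambda)$ and $x+O(\lambda^2)$.
Fix $\lambda$ so small that they are within $\eta/2$ of $(0,x)$, and denote the last two entries by $(y',z')$.
If $x=0$, we do nothing in $B'$ and put $(y',z')=(0,0)$.

By \eqref{eq:toric}, the models $P_{1/4}$ and $P_{3/4}$ have $(d_1,e)$ equal to
\[
\mathbf u_1=(-6,\tfrac12),\qquad \mathbf u_2=(-8,-\tfrac12).
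\]
Let $\mathbf u_3$ be the vector $(d_1,e)$ of Proposition~\ref{prop:positive}.
The inequality $d_1>16|e|$ shows that $-\mathbf u_3$ is interior to the cone spanned by $\mathbf u_1$ and $\mathbf u_2$.
Hence
\[
(y-y',z-z')=t_1\mathbf u_1+t_2\mathbf u_2+t_3\mathbf u_3
\]
for some $t_i\geq0$.
Insert $\lfloor t_i/\mu\rfloor$ copies of the $i$-th model, scaled by $\mu$, into $B''$.
Together they have defect $(0,0,y-y',z-z')+O(\mu)$, and a sufficiently small $\mu$ completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $0<\int_X\omega^3-v<\int_U\omega^3$.
By Vitali's covering theorem, $U$ contains finitely many disjoint closed Darboux balls whose total volume, measured by $\omega^3$, exceeds $\int_X\omega^3-v$.
Choose three further Darboux balls $B_1,B_2,B_3\subset U$, disjoint from these and from each other.

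We first place an adjustable modification in $B_1$.
It consists of three point blow-ups of distinct sizes $s_1,s_2,s_3$, and a copy of $P_t$ scaled by a fixed $\lambda>0$.
By \eqref{eq:point} and \eqref{eq:toric}, the derivative of its defect in $s_i$ is $(-3s_i^2,-4s_i,-4,0)$, and the last entry of the derivative in $t$ is $-2\lambda$.
So the defect is a local diffeomorphism in the parameters $(s_1,s_2,s_3,t)$.
Fix values of the parameters, with $\lambda$ and the $s_i$ so small that the volume remains larger than $v$.
There is $\eta>0$ such that, by varying the parameters, we can change the defect by any vector of length less than $\eta$.

Next blow up the centers of the Vitali balls, with sizes chosen so that the volume becomes exactly $v$.
By Lemma~\ref{lem:approx}, a modification in $B_2$ then brings $(\wt\omega^3,c_1\wt\omega^2,c_1^2\wt\omega,c_2\wt\omega)$ within $\eta/2$ of $(v,x,y,z)$.

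The numbers $c_1^3$ and $c_3$ of the manifold obtained so far are even.
By Lemma~\ref{lem:chern} there is a modification of $\C^3$ changing them to $a$ and $b$.
Rescale it so that it fits into $B_3$ and its defect has length less than $\eta/2$, and insert it there.
Finally, adjust the parameters in $B_1$ to make the four real numbers exactly $(v,x,y,z)$.
This last step is a deformation and does not change the Chern numbers.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geography}]
The congruences hold on every closed almost complex $6$-manifold (see \cite{Hal}), so the conditions are necessary.
Conversely, by \cite{TY} every multiple of $24$ is the number $c_1c_2$ of a closed symplectic $6$-manifold $X$ with $\pi_1(X)\cong G$.
Rescale its form so that its volume exceeds the prescribed one, and apply Theorem~\ref{thm:main} with $U=X$.
Modifications preserve both $c_1c_2$ and the fundamental group.
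\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alldim}]
The case $n=3$ is contained in Theorem~\ref{thm:main}, so let $n\geq4$.
After a deformation and rescaling, we can assume that $[\omega]=c_1(L)$ for a line bundle $L$.
We use the theorem of Donaldson \cite{Don} and Auroux \cite{Aur} that asymptotically holomorphic sections of $\C^l\otimes L^k$ can be made uniformly transverse to zero by arbitrarily $C^1$-small perturbations, and then have symplectic zero sets for large $k$.
First make a triple $(s_1,s_2,s_3)$ uniformly transverse.
Then do the same for a quadruple $(s_0,s_1,s_2,s_3)$, by a perturbation small enough to preserve the first property.
We obtain closed symplectic submanifolds
\[
Y=\{s_1=s_2=s_3=0\},\qquad Z=Y\cap\{s_0=0\},
\]
possibly disconnected.
The normal bundle of $Y$ is $\C^3\otimes L^k|_Y$, and $Z$ is a hypersurface of $Y$ dual to $c_1(L^k|_Y)$.

Make a small blow-up along $Z$, using a tubular neighborhood and a tame almost complex structure adapted to $Y$.
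The proper transform $\widehat Y\cong Y$ is symplectic, and its normal bundle is that of $Y$ tensored with $L^{-k}$, hence trivial.
So $\widehat Y$ has a neighborhood symplectomorphic to $\widehat Y\times B$, where $B\subset\C^3$ is a ball.

The product of $\widehat Y$ with a modification of $B$ is a modification of this neighborhood.
If the modification of $B$ has defect $(d_3,d_2,d_1,e)$, then the number $c_1\omega^{n-1}$ changes by
\[
\binom{n-1}{2}\,d_2\int_{\widehat Y}\omega^{n-3}+\binom{n-1}{3}\,d_3\int_{\widehat Y}c_1(\widehat Y)\,\omega^{n-4}.
\]
By Lemma~\ref{lem:approx} we can take $d_2$ arbitrarily large while $|d_3|\leq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BDPP}]
(1) Let $X=T^4\times T^2$ with a product of flat K\"ahler forms, let $D\subset T^2$ be a closed disk, and put $U=T^4\times\operatorname{Int}D$.
Theorem~\ref{thm:main} gives a modification $\wt X$ supported in $U$ with $c_1\wt\omega^2>0$.
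Then $\wt X\times T^{2n-6}$ has $c_1\omega^{n-1}>0$.
It contains the open set
\[
O=T^{2n-2}\times S,\qquad S=T^2\setminus D,
\]
on which the form is the original product form.
Choose a compatible $J$ equal to the product complex structure on $O$.

Suppose that a non-constant $J$-holomorphic map $f$ from $S^2$ meets $O$.
Let $\Sigma$ be a component of $f^{-1}(O)$.
The projection $h:\Sigma\to S$ is proper and holomorphic.
If $h$ is constant, then $\Sigma$ is compact, so $\Sigma=S^2$.
In this case $f$ maps into a complex torus and is constant, a contradiction.

Hence $h$ is a branched covering of finite degree $d\geq1$.
The surface $S$ contains two loops which avoid the branch values and have intersection number $1$.
Their preimages are $1$-cycles in $\Sigma\subset S^2$ with intersection number $d$, which is impossible.

(2) By \cite{FP}, every finitely presented group is the fundamental group of a closed symplectic $6$-manifold $X$ with $c_1=0$.
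Such an $X$ is not uniruled, since an invariant with a point insertion requires a class of Chern number at least $2$.
Uniruledness is invariant under deformations and, by \cite{HLR}, under symplectic blow-ups and blow-downs.
Thus no modification of $X$ is uniruled, and Theorem~\ref{thm:main} provides one with $c_1\wt\omega^2>0$.
\end{proof}

\section{An example}\label{sec:example}

We finish with an example that needs only Proposition~\ref{prop:large}.
Let $C$ be a complex curve of genus two, embedded in its Jacobian $A$.
Let $\tau$ be the translation invariant K\"ahler form on $A$ dual to $C$, so that $\int_A\tau^2=\int_C\tau=2$.
Let $\varphi$ be a non-zero holomorphic $2$-form on $A$, and put $\sigma=\tau+\operatorname{Re}\varphi$.
The curve $C$ is symplectic for $\sigma$, because $\varphi|_C=0$.
Since $\tau\wedge\varphi=0$, we have
\[
(\sigma-u\tau)^2=(1-u)^2\tau^2+(\operatorname{Re}\varphi)^2>0\qquad\text{for all }u\in\R .
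\]
The hypothesis of Proposition~\ref{prop:large} therefore holds for every $s$.

\begin{theorem}\label{thm:example}
Let $T$ be an elliptic curve, and let $\wt X$ be the projective threefold obtained by blowing up $A\times T$ along $C\times\{0\}$.
For every $s>0$ there is a symplectic form $\omega_s$ on $\wt X$, deformation equivalent to a K\"ahler form, with
\[
c_1\omega_s^2=2s(s-2).
\]
It has a compatible almost complex structure whose holomorphic spheres do not cover $\wt X$.
\end{theorem}

\begin{proof}
Give $T$ an area form $\omega_T$ of total area greater than $s$.
It contains a disk $D(R)$ with $R>s$, centered at $0$ and with non-dense image.
Apply Proposition~\ref{prop:large} to $A\times D(R)$.
The value of $c_1\omega_s^2$ is given by \eqref{eq:curve} with $g=2$ and $\alpha=2$.
The forms $\tau+t\operatorname{Re}\varphi+\omega_T$, $0\leq t\leq1$, all tame the complex structure of $A\times T$.
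So their small blow-ups connect $\omega_s$ to a K\"ahler form.
The last assertion follows as in the proof of Corollary~\ref{cor:BDPP}(1).
\end{proof}

\begin{remark}
Every K\"ahler form on $\wt X$ has $c_1\omega^2<0$, since the canonical class is the exceptional divisor.
Thus the sign of $c_1\omega^2$ can change within the deformation class of a K\"ahler form on a threefold which is not uniruled.
\end{remark}

The positivity of $c_1\omega^2$ in our examples comes from exceptional divisors, so the method says nothing about manifolds without them.
Moreover, the class of the form differs from the pull-back of a symplectic class only by exceptional classes.
We do not know the answers to the following.

\begin{problem}\label{prob}
Is there a closed symplectic $6$-manifold with $c_1\omega^2>0$ all of whose genus zero Gromov--Witten invariants in classes of positive Chern number vanish?
Is the ratio $c_1\omega^2/\omega^3$ bounded above on closed symplectic $6$-manifolds with integral class $[\omega]$?
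\end{problem}

\end{document}
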